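\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fK}{\mathfrak{K}}
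\newcommand{\fV}{\mathfrak{V}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}

\title[Doubly periodic internal gravity waves]{Doubly periodic internal gravity waves in continuously stratified fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Euler equations for a continuously stratified fluid between two horizontal walls, and prove that they have genuinely three-dimensional, doubly periodic travelling waves. The waves bifurcate from any smooth, stably stratified parallel current that has a long-wave mode without critical layers and with nonzero Korteweg--de Vries coefficient. There is no surface tension, and neither the shear nor the stratification has to be weak. For almost every admissible pair of wave numbers, waves exist for \emph{all} small amplitudes and agree with a formal Stokes series to any prescribed order. The linearised problem is hyperbolic or of mixed type and has small divisors. We overcome them by using the mean flow as a control, which satisfies a geometric control condition. The iteration that completes the proof is given in abstract form in an appendix.
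\end{abstract}
\maketitle

\section{Introduction}

An inviscid, incompressible fluid of variable density fills the channel $\R^2\times(0,d)$, with coordinates $(x_1,x_2,x_3)$. We look for waves of permanent form that travel in the $x_1$-direction. In a frame following the wave, the velocity $\bm u$, the density $\rho>0$ and the pressure $\mathsf p$ satisfy
\begin{equation}\label{eq:euler}
\begin{aligned}
\rho(\bm u\cdot\nabla)\bm u+\nabla\mathsf p+g\rho\,e_3&=0&&\text{in }\R^2\times(0,d),\\
\bm u\cdot\nabla\rho=0,\qquad\nabla\cdot\bm u&=0&&\text{in }\R^2\times(0,d),\\
u_3&=0&&\text{on }x_3=0\text{ and }x_3=d,
\end{aligned}
\end{equation}
where $g>0$. A solution is \emph{doubly periodic} with wave numbers $k,l>0$ if it has period $2\pi/k$ in $x_1$ and period $2\pi/l$ in $x_2$. It is \emph{genuinely three-dimensional} if there is no horizontal direction in which it is constant.

The waves will ride on a current $U(x_3)e_1$ in a fluid of density $\rho_0(x_3)$. Throughout, $U,\rho_0\in C^\infty[0,d]$, and $\rho_0$ is positive, nonincreasing and not constant. For a wave speed $c>\max U$ we write
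\[
b=-g\rho_0'\ge0,\qquad \mu_c=\rho_0(c-U)^2>0 .
\]
A \emph{long-wave mode} is a pair $c_0>\max U$, $W_0\ne0$ such that
\begin{equation}\label{eq:long}
(\mu_{c_0}W_0')'+bW_0=0,\qquad W_0(0)=W_0(d)=0 .
\end{equation}
There are infinitely many such modes when $U$ is constant. We call the mode \emph{non-degenerate} if
\begin{equation}\label{eq:kdv}
\int_0^d\mu_{c_0}(W_0')^3\,dz\neq0 .
\end{equation}
This is the usual condition that the nonlinear term in the Korteweg--de Vries equation of the mode does not vanish \cite{Benney}.

\subsection{Background}
In two dimensions \eqref{eq:euler} reduces to one elliptic equation for a stream function, and the existence theory is well developed. We refer to Turner \cite{Turner}, to Bona, Bose and Turner \cite{BBT}, to Walsh \cite{Walsh} for the case of a free surface, and to the survey \cite{Survey}.

In three dimensions the known doubly periodic waves have piecewise constant density. Irrotational surface waves with surface tension were found by Reeder and Shinbrot \cite{RS} and by Craig and Nicholls \cite{CN}. Iooss and Plotnikov \cite{IP} removed the surface tension by solving a small-divisor problem, at the price of restricting the amplitude to a set of Cantor type. Gravity-capillary waves with vorticity were constructed on Beltrami flows by Lokharu, Seth and Wahl\'en \cite{LSW}, and were recently continued globally by Hilder, To and Wahl\'en \cite{HTW}. Seth, Varholm and Wahl\'en \cite{SVW} obtained waves with small vorticity and closed streamlines, adapting an idea of Lortz \cite{Lortz}.

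The results closest to ours concern internal waves in layered fluids with interfacial tension. Nilsson \cite{Nilsson} treated two irrotational layers, and Seth \cite{Seth} treated any number of Beltrami layers. One motive for using many layers in \cite{Seth} is to imitate a continuous stratification, an approximation that Chen and Walsh \cite{CW} have justified for certain two-dimensional waves. To our knowledge, no genuinely three-dimensional doubly periodic wave has been constructed in a continuously stratified channel itself.

There are two obstacles. First, density gradients create vorticity, so there is no velocity potential and no Beltrami ansatz. One must solve transport equations along the streamlines, and these come with solvability conditions. In a homogeneous fluid such conditions lead to the rigidity theorem of Seth, Varholm, Wahl\'en and Weber \cite{SVWW} near shear flows. Second, the linear equation for the $n$th harmonic in $x_1$ is \emph{hyperbolic} in $(x_2,x_3)$ wherever the buoyancy frequency $\sqrt{b/\rho_0}$ exceeds $nk(c-U)$, and elliptic where it is smaller. Every internal wave has a hyperbolic region for $n=1$, and periodicity in $x_2$ then produces small divisors. Operators of this kind are very sensitive to perturbations, which can focus their rays on attractors \cite{CSR,DWZ}.

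\subsection{Main result and structure of the article}
Each long-wave mode continues to a family of solutions $c_*=c_*(k,l)>\max U$, $W\neq0$ of the Taylor--Goldstein problem
\begin{equation}\label{eq:TG}
(\mu_{c_*}W')'+\Big(1+\frac{l^2}{k^2}\Big)(b-k^2\mu_{c_*})W=0,\qquad W(0)=W(d)=0 .
\end{equation}
The family is defined on a connected open set $\fK\subset(0,\infty)^2$, described in Section~\ref{sec:trivial}. This set contains all small $(k,l)$, and it is the whole quadrant if $U$ is constant.

\begin{theorem}\label{thm:main}
Fix a non-degenerate long-wave mode. For almost every $(k,l)\in\fK$ and every integer $s\ge1$ there are $\eps_0>0$ and a continuous curve
\[
[0,\eps_0)\ni\eps\longmapsto(\bm u,\rho,\mathsf p)\in C^s(\R^2\times[0,d])
\]
of doubly periodic solutions of \eqref{eq:euler} such that, in $C^s$,
\begin{align*}
\bm u&=(U(x_3)-c_*)e_1+O(\eps),\\
\rho&=\rho_0(x_3)-\eps\rho_0'(x_3)W(x_3)\cos(kx_1)\cos(lx_2)+O(\eps^2).
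\end{align*}
In particular, these solutions are genuinely three-dimensional for $\eps>0$.

Without \eqref{eq:kdv}, the same conclusion holds for almost every $(k,l)\in\fK$ such that $b<4k^2\mu_{c_*}$ on $[0,d]$.
\end{theorem}

Section~\ref{sec:examples} shows that the first statement covers every mode of a uniformly stratified fluid at rest. The second gives three-dimensional waves on \emph{every} stratification at rest. The sharper Theorem~\ref{thm:exist} replaces ``almost every'' by explicit conditions, and states that the waves agree with a Stokes series to any prescribed order. The number $\eps_0$ depends on $s$. We do not claim uniqueness, and the density need not be constant along the walls.

The proof exploits the fact that steady flows with closed streamlines are underdetermined. Once the momentum equation has been averaged along the streamlines, one function of two variables remains free. It describes the mean flow, and it acts on the oscillating part of the flow through its interaction with the wave itself. We show that this interaction is effective somewhere on every ray of every hyperbolic harmonic. The linearised operator then has a right inverse for all small amplitudes $\eps>0$, so no amplitudes have to be excluded.

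Several tools are borrowed. Our labels are those of the generalised Lagrangian mean of Andrews and McIntyre \cite{AM}. Closed streamlines were used in \cite{Lortz,SVW}, and G\'omez-Serrano, Liehr and Taylor \cite{GLT} combined a parametrisation of closed field lines with a Nash--Moser scheme. The geometric control condition is that of Bardos, Lebeau and Rauch \cite{BLR}. The passage from damping to control follows Russell \cite{Russell}, and the use of defect measures for damped waves follows Lebeau \cite{Lebeau}. We linearise with a version of Alinhac's good unknown \cite{Alinhac}, and iterate with approximate inverses as in Zehnder \cite{Zehnder}, starting from an approximate solution as in \cite{IP}.

Section~\ref{sec:spaces} fixes notation. In Section~\ref{sec:flat} we straighten the streamlines and solve the averaged equations. Section~\ref{sec:lin} contains the Stokes series and the linearisation. The existence theorem is proved in Section~\ref{sec:exist} under an assumption on $(k,l)$, which is verified almost everywhere in Section~\ref{sec:ass}. Appendix~\ref{sec:NM} contains the iteration.

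\subsection{Trivial solutions}\label{sec:trivial}
For each $c$, a solution of \eqref{eq:euler} is given by $\bm u=(U-c)e_1$, $\rho=\rho_0$ and $\mathsf p=P_0(x_3)$, where $P_0'=-g\rho_0$. To describe the linear waves on these flows, consider for $c>\max U$ and $\sigma\ge0$ the problem
\[
-(\mu_cW')'+\sigma\mu_cW=\Lambda bW,\qquad W(0)=W(d)=0 .
\]
Its eigenvalues $0<\Lambda_1(c,\sigma)<\Lambda_2(c,\sigma)<\cdots$ are simple, and hence real analytic. They tend to infinity with $c$, and differentiating the equation gives
\begin{equation}\label{eq:mono}
\partial_c\Lambda_i>0,\qquad\partial_\sigma\Lambda_i>0,\qquad\sigma\,\partial_\sigma\Lambda_i<\Lambda_i .
\end{equation}
Equation \eqref{eq:long} says that $\Lambda_\iota(c_0,0)=1$ for some index $\iota$. We use
\[
\sigma=k^2+l^2\in(0,\infty),\qquad\lambda=1+l^2/k^2\in(1,\infty)
\]
as alternative coordinates on the quadrant. Let $\fK$ be the set where $\Lambda_\iota(c,\sigma)=\lambda$ has a solution $c=c_*>\max U$. This equation is \eqref{eq:TG}, and we normalise $W'(0)=W_0'(0)=1$.

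By \eqref{eq:mono}, $\fK$ is open, contains all points with small $\sigma$, and is preserved when $\sigma$ decreases or $\lambda$ increases. It is therefore connected. Moreover, $c_*$ and $W$ are analytic on $\fK$ and extend analytically to $(\sigma,\lambda)=(0,1)$, where they equal $c_0$ and $W_0$. If $U$ is constant, then $\Lambda_\iota$ is proportional to $(c-U)^2$, so $\fK$ is the whole quadrant. We abbreviate $\mu_*=\mu_{c_*}$.

\section{Functional analytic setting}\label{sec:spaces}

Let $\T=\R/2\pi\mathbb Z$, $Q=\T\times(0,d)$ and $\Omega=\T\times Q$, with coordinates $(x,y,z)$. We write $\|\cdot\|_s$ for the norm of $H^s(\Omega)$, where $s\ge0$ is an integer, and $(\cdot,\cdot)$ for the $L^2$ inner product. Functions in linear problems may be complex valued. The mean of $f$ with respect to $x$ is $\av f$, and $f^\circ=f-\av f$. We say that $f$ is \emph{oscillating} if $\av f=0$. The multiplier $|\partial_x|$ is invertible on oscillating functions. The \emph{degree} of a function is its degree as a trigonometric polynomial in $x$.

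A scalar function is \emph{symmetric} if it is even in $x$ and in $y$. A vector field is symmetric if its components have the parities of the gradient of a symmetric function.

Let $\fV$ be the space of smooth, oscillating, divergence-free fields on $\overline\Omega$ with $v_3=0$ on $\partial\Omega$. These fields are orthogonal to gradients. Solving a Neumann problem, we can write every oscillating field as $f=\PP f+\nabla q$, where $q$ is oscillating and $\PP$ is the orthogonal projection onto the closure of $\fV$. The operator $\PP$ is bounded on each $H^s$ and commutes with horizontal translations and reflections.

A \emph{fibre operator} is a family $B(y,z)$ of bounded operators on the oscillating fields in $L^2(\T)^3$ such that $(x,y,z)\mapsto \mathsf t_xB(y,z)\mathsf t_{-x}$ is smooth on $\overline\Omega$ in operator norm. Here $\mathsf t_x$ denotes translation. We write $|B|_s$ for the $C^s$ norm of this map. Examples are compositions of multiplications by smooth functions and bounded Fourier multipliers in $x$. Leibniz' rule and interpolation give
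\begin{equation}\label{eq:tame}
\begin{aligned}
\|Bv\|_s&\le C(|B|_0\|v\|_s+|B|_s\|v\|_0),\\
\|[\partial_y^s,B]v\|_1&\le C(|B|_1\|v\|_s+|B|_{s+1}\|v\|_0).
\end{aligned}
\end{equation}

All pseudodifferential operators below are classical, act in $(y,z)$, and have kernels with compact support in $Q\times Q$. Suppose that $A$ is a scalar operator of this kind of order one, or that $A=|\partial_y|$. The commutator of $A$ with an exponential of frequency $j$ has norm $O(|j|)$ on $L^2$. Expanding $B$ in a Fourier series, after a cutoff in the first case, we obtain
\begin{equation}\label{eq:comm}
\|[A,B]v\|_0\le C|B|_4\|v\|_0 .
\end{equation}

We shall use the following theorem of G\'erard \cite{Gerard} and Tartar \cite{Tartar}. Every sequence $v\rightharpoonup0$ in $L^2(Q)^2$ has a subsequence with a \emph{defect measure}. This is a nonnegative Hermitian matrix-valued Radon measure $\mathsf m$ on $Q\times S^1$ such that $(Av,v)\to\int\tr(a\,d\mathsf m)$ for every pseudodifferential operator $A$ of order zero with principal symbol $a$. If a first-order differential operator with principal symbol $a$ maps the sequence to one that tends to zero in $H^{-1}_{\rm loc}$, then $a\mathsf m=0$.

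Constants may depend on $\rho_0,U,k,l$, on Sobolev indices and on the order of the Stokes approximation. They never depend on $\eps$.

\section{Flattening}\label{sec:flat}

We choose coordinates in which the streamlines are the lines parallel to the $x$-axis, with $x$ proportional to the travel time. Let $X=\mathrm{id}+\xi$, where $\xi$ is periodic, small in $C^1$, and satisfies $\xi_3=0$ on $\partial\Omega$. Then $\Phi=(X_1/k,X_2/l,X_3)$ is a diffeomorphism of $\R^2\times[0,d]$. Put
\[
G=\diag(1,k^2/l^2,k^2),\qquad\theta=DX^TGX_{xx},\qquad J=\det DX .
\]

\begin{proposition}\label{prop:flat}
Let $\xi\in C^2$ and $P\in C^1$, and let $\mu,R\in C^1$ be positive and independent of $x$. If
\begin{equation}\label{eq:flat}
\cE:=\mu\theta+R\nabla X_3+\nabla P=0,\qquad J^\circ=0,
\end{equation}
then a doubly periodic solution of \eqref{eq:euler} is given by
\[
\bm u\circ\Phi=-k\sqrt{g\mu/R}\;\Phi_x,\qquad\rho\circ\Phi=R/g,\qquad\mathsf p\circ\Phi=P .
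\]
\end{proposition}

\begin{proof}
In the new coordinates $\bm u\cdot\nabla=-kV\partial_x$, where $V=\sqrt{g\mu/R}$ is independent of $x$. Hence $\bm u\cdot\nabla\rho=0$ and $\nabla\cdot\bm u=-kJ^{-1}(VJ)_x=0$. Also $u_3=0$ on the walls. Finally, $\rho(\bm u\cdot\nabla)\bm u=k^2\mu\Phi_{xx}$, so multiplying the momentum equation by $D\Phi^T$ gives $\cE=0$.
\end{proof}

\subsection{Reduction to the oscillating part}\label{sec:red}
We label each streamline by its mean position, which means that $\xi$ is oscillating. Integration by parts in $x$ gives
\[
\av\theta=-\nabla K,\qquad\text{where }K=\tfrac12\av{\xi_x\cdot G\xi_x}.
\]
The mean of the equation $\cE=0$ is therefore $\nabla\av P=\mu\nabla K-Re_3$. It holds whenever $\av P$ is a function of $K$ and $z$ with partial derivatives $\mu$ and $-R$.

On the part of $Q$ where $K_y\ne0$, the pair $(K,z)$ forms local coordinates. The corresponding coordinate vector fields are
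\[
\partial_K=K_y^{-1}\partial_y,\qquad\partial_Z=\partial_z-K_z\partial_K,
\]
and we denote them by subscripts. For any function $\phi(y,z)$ compactly supported in that part of $Q$, and any oscillating function $p$, we set
\begin{equation}\label{eq:ansatz}
\mu=\mu_c+\phi_K,\qquad R=g\rho_0-\mu_c'K-\phi_Z,\qquad P=P_0+\mu_cK+\phi+p .
\end{equation}
Here $\mu_c,\rho_0,P_0$ are functions of $z$, and a prime denotes $\partial_z$. Then $\av\cE=0$ identically, and \eqref{eq:flat} becomes
\begin{equation}\label{eq:F}
\cF(\xi,p,\phi,c):=(\cE,J^\circ)=0 .
\end{equation}
The map $\cF$ has oscillating values and preserves symmetry. Thus \eqref{eq:F} consists of four oscillating equations for the four oscillating unknowns $(\xi,p)$, and $\phi$ is still at our disposal.

\section{The linearised problem}\label{sec:lin}

\subsection{The Stokes series}
For $\phi=0$ the map $\cF$ is polynomial in $(\xi,p,c)$. Its linear part at $c=c_*$ is
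\begin{equation}\label{eq:lin0}
(\mu_*G\xi_{xx}+b\xi_3e_3+\nabla\varpi,\ \nabla\cdot\xi),\qquad\varpi=p+g\rho_0\xi_3 .
\end{equation}
On the Fourier mode $e^{i(nx+jy)}$ with $n\ne0$, the horizontal equations and the divergence equation express $\xi_1,\xi_2,\varpi$ in terms of $\xi_3'$ and the data. What remains is the Dirichlet problem for
\[
\cD_{nj}\xi_3=(\mu_*\xi_3')'+\lambda_{nj}(b-n^2k^2\mu_*)\xi_3,\qquad\lambda_{nj}=1+\frac{j^2l^2}{n^2k^2}.
\]
We have $\cD_{11}W=0$, and we impose the non-resonance condition
\begin{equation}\label{eq:nonres}
\cD_{nj}\text{ is injective for all }n\ge1,\ j\ge0\text{ with }(n,j)\ne(1,1).
\end{equation}
The symmetric kernel of \eqref{eq:lin0} is then one-dimensional. Its displacement field is
\[
\xi^{(1)}=\big(-\lambda^{-1}W'\sin x\cos y,\ -(1-\lambda^{-1})W'\cos x\sin y,\ W\cos x\cos y\big).
\]

\begin{lemma}\label{lem:stokes}
If \eqref{eq:nonres} holds, then \eqref{eq:F} with $\phi=0$ has a formal solution
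\[
\xi=\sum_{m\ge1}\eps^m\xi^{(m)},\qquad p=\sum_{m\ge1}\eps^mp^{(m)},\qquad c=c_*+\sum_{m\ge2}\eps^mc_m .
\]
Here $\xi^{(m)}$ and $p^{(m)}$ are real, smooth, symmetric and oscillating. They are trigonometric polynomials of degree at most $m$ in each of $x$ and $y$, and $\xi_3^{(m)}=0$ on $\partial\Omega$.
\end{lemma}

\begin{proof}
At order $m\ge2$ we must invert \eqref{eq:lin0} on the sum of a known trigonometric polynomial of degree at most $m$ and the term $c_{m-1}(\partial_c\mu_c|_{c_*}G\xi^{(1)},0)$. By \eqref{eq:nonres} there is only one solvability condition, namely orthogonality to $(\xi^{(1)},-\varpi^{(1)})$. It determines $c_{m-1}$, because $\partial_c\mu_c>0$. The quadratic terms contain only even harmonics, so $c_1=0$.
\end{proof}

We fix the series by requiring $(\xi^{(m)},\xi^{(1)})=0$ for $m\ge2$. It gives $K=\eps^2K^{(2)}+O(\eps^3)$, where
\begin{equation}\label{eq:K2}
K^{(2)}=\tfrac14\big((\lambda-1)\lambda^{-2}W'^2+\varkappa\cos^2y\big),\qquad\varkappa=k^2W^2+(2-\lambda)\lambda^{-2}W'^2 .
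\end{equation}

\subsection{The derivative at a general point}
Let $(\xi,p,\phi)$ be real, smooth and as in Section~\ref{sec:red}. Define the $3\times3$ matrices
\begin{gather*}
\mathsf S=DX^TG\,DX,\qquad\mathsf T=DX^TG\,DX_x-DX_x^TG\,DX,\\
\mathsf V=\theta(\nabla\mu)^T+\nabla X_3(\nabla R)^T,
\end{gather*}
the $3\times2$ matrix $Y=(-\theta^\circ,\nabla\xi_3)$, and
\[
H=\begin{pmatrix}\phi_{KK}&\mu_c'+\phi_{KZ}\\ \mu_c'+\phi_{KZ}&b+\mu_c''K+\phi_{ZZ}\end{pmatrix}.
\]
For oscillating $\zeta$ put
\begin{equation}\label{eq:bigL}
\mathbf L\zeta=\Big(-\mu(\mathsf S\zeta_x)_x-\mu\big(\mathsf T\zeta_x+\tfrac12\mathsf T_x\zeta\big)+\tfrac12(\mathsf V+\mathsf V^T)\zeta\Big)^\circ+YH\av{Y^T\zeta},
\end{equation}
and set
\[
L=\av J^{-1}|\partial_x|^{-1}\mathbf L|\partial_x|^{-1},\qquad M\psi=|\partial_x|^{-1}Y(\psi_K,\psi_Z)^T .
\]
The matrices $\mathsf S$ and $H$ are symmetric, $\mathsf T$ is antisymmetric, and $\mu,H,\av J$ do not depend on $x$. Hence $L$ is a \emph{self-adjoint fibre operator}. In particular, it does not differentiate in $y$ or $z$.

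\begin{lemma}\label{lem:der}
Let $v,q$ be oscillating with $v_3=0$ on $\partial\Omega$, and let $\psi(y,z)$ be compactly supported where $K_y\neq0$. Put $\zeta=\av J^{-1}|\partial_x|^{-1}v$, $\eta=\zeta-\av{D\xi\,\zeta}$ and
\begin{equation}\label{eq:good}
\delta\xi=DX\eta,\qquad\delta p=(\eta\cdot\nabla P)^\circ-|\partial_x|q,\qquad\delta\phi=\psi-\phi_K\av{\theta\cdot\eta}.
\end{equation}
Then $\delta\xi$ is oscillating and $\delta\xi_3=0$ on $\partial\Omega$. The derivative of $\cF$ in this direction, with $c$ fixed, is
\begin{align*}
\delta\cE&=-|\partial_x|(Lv+\nabla q+M\psi)+\big((\eta\cdot\nabla)\cE+D\eta^T\cE-\tfrac12(\nabla\times\cE)\times\zeta\big)^\circ,\\
\delta J^\circ&=|\partial_x|^{-1}\nabla\cdot v+\big(\nabla\cdot(J^\circ\eta)\big)^\circ .
\end{align*}
\end{lemma}

\begin{proof}
We have $\av{DX\eta}=\av\eta+\av{D\xi\,\zeta}=0$. On $\partial\Omega$ both $\zeta_3$ and $\zeta\cdot\nabla\xi_3$ vanish, so $\eta_3=\delta\xi_3=0$ there. The second formula follows from $\delta J=\nabla\cdot(J\eta)$.

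For a quantity $f$ that is independent of $x$, write $\dot f=\delta f-\av\eta\cdot\nabla f$. Integration by parts gives $\delta K=-\av{\theta\cdot\eta}$. Therefore $\dot K=-\av{\theta^\circ\cdot\zeta}$, while $\dot z=-\av{\eta_3}=\av{\nabla\xi_3\cdot\zeta}$. In other words, $(\dot K,\dot z)^T=\av{Y^T\zeta}$. We now vary $\phi_K=\phi_y/K_y$ and $\phi_Z=\phi_z-K_z\phi_K$, using $\delta\phi=\psi+\phi_K\delta K$. The derivatives of $\delta K$ cancel, and
\[
\delta(\phi_K)=\phi_{KK}\delta K+\psi_K,\qquad\delta(\phi_Z)=\phi_{KZ}\delta K+\psi_Z .
\]
By \eqref{eq:ansatz}, $H$ is the Jacobian matrix of $(\mu,-R)$ with respect to $(K,z)$. Consequently
\begin{equation}\label{eq:dots}
(\dot\mu,-\dot R)^T=H\av{Y^T\zeta}+(\psi_K,\psi_Z)^T .
\end{equation}

Next, $\delta X=(\eta\cdot\nabla)X$ and $\delta X_{xx}=(\eta\cdot\nabla)X_{xx}+2DX_x\zeta_x+DX\zeta_{xx}$. Regard $\cE$ as the one-form $\mu\,GX_{xx}\cdot dX+R\,dX_3+dP$ and separate its Lie derivative along $\eta$. Since $2DX^TG\,DX_x=\mathsf S_x+\mathsf T$, we find
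\begin{align*}
\delta\cE={}&(\eta\cdot\nabla)\cE+D\eta^T\cE+\mu(\mathsf S\zeta_x)_x+\mu\mathsf T\zeta_x-\mathsf V\zeta\\
&+\dot\mu\,\theta+\dot R\,\nabla X_3+\nabla(\delta P-\eta\cdot\nabla P).
\end{align*}
The left side is oscillating, so we may take the oscillating part of the right side. It remains to insert \eqref{eq:dots} and the identity $(\nabla\times\cE)\times\zeta=\mu\mathsf T_x\zeta+(\mathsf V-\mathsf V^T)\zeta$.
\end{proof}

Let $L_0$ denote $L$ at the trivial solution with $c=c_*$. On the mode $e^{inx}$ it is multiplication by
\begin{equation}\label{eq:L0}
L_{nn}=\mu_*G-\frac b{n^2}e_3e_3^T=\mu_*\diag\Big(1,\frac{k^2}{l^2},-\frac{k^2}{l^2}\tau_n\Big),\qquad\tau_n=l^2\Big(\frac b{n^2k^2\mu_*}-1\Big).
\end{equation}
Let $n_0$ be the largest $n$ for which $\tau_n\ge0$ somewhere on $[0,d]$. Multiplying \eqref{eq:TG} by $W$ and integrating shows that $\tau_1>0$ somewhere, so $n_0\ge1$. We write $\Pi$ for the projection onto the modes $0<|n|\le n_0$. The operator $L_0$ is uniformly positive on the remaining modes.

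\subsection{The coupling to the mean flow}\label{sec:coupling}
Assume \eqref{eq:nonres}. Let $(\xi_\eps,p_\eps,c_\eps)$ be the Stokes series truncated at an order $N\ge n_0$. Let $L_\eps$ and $M_\eps$ be the operators $L$ and $\eps^2M$ at this point, with $\phi=0$, and put
\[
\cA_\eps(v,q,\psi)=L_\eps v+\nabla q+M_\eps\psi .
\]
For $\psi$ supported in a fixed compact set where $K^{(2)}_y\ne0$, this operator is analytic in $\eps$ near $0$. By Lemma~\ref{lem:stokes}, its coefficient of $\eps^j$ shifts the frequency in $x$ by at most $j$. Here $\psi$ has frequency zero.

We shall need the terms with the largest possible shift. Let $\xi_n(y,z)$ be the coefficient of $e^{inx}$ in $\xi^{(n)}$, and let $\theta_n$ be the coefficient of $\eps^ne^{inx}$ in $\theta$. For $1\le m<n$, let $L_{nm}(y,z)$ be the matrix with which $L_\eps$ maps frequency $m$ to frequency $n$ at order $\eps^{n-m}$. These quantities do not depend on $N\ge n$. The coefficient of $\eps^ne^{inx}$ in $M_\eps\psi$ is $(\psi_y/K_y^{(2)})M_n$, where
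\begin{equation}\label{eq:Mn}
M_n=-\theta_n/n=nG\xi_n+(\text{terms bilinear in }\xi_j,\xi_{n-j},\ 0<j<n).
\end{equation}
Neither the last term of \eqref{eq:bigL} nor the corrections $c_\eps-c_*$, $K$ and $\av J-1$ contribute to $L_{nm}$. Thus $L_{nm}$ is a sum of terms linear in $\xi_{n-m}$ and terms bilinear in $\xi_j,\xi_{n-m-j}$. All these terms may contain first derivatives of the $\xi_j$, and their coefficients are polynomials in $G,\mu_*,\mu_*',b$.

Fix $n\ge1$ and a point where $b>0$, and let $e=(0,t,1)$. Define recursively
\begin{equation}\label{eq:rec}
\begin{aligned}
r_m&=M_m+\sum_{j<m}L_{mj}\mathsf v_j&&(1\le m\le n),\\
\mathsf v_m&=-\frac{e_1\cdot r_m}{\mu_*}\,e_1-\frac{e\cdot r_m}{b(n^{-2}-m^{-2})}\,e&&(1\le m<n).
\end{aligned}
\end{equation}
The \emph{coupling coefficient} of the $n$th harmonic is $\gamma_n(y,z,t)=e\cdot r_n$. It is a polynomial in $t$, and a trigonometric polynomial in $y$ of degree at most $n$. For example, $\gamma_1=\frac12(k^2W\cos y-\lambda^{-1}tW'\sin y)$.

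\begin{definition}
The \emph{control set} $\cG$ consists of the points $(y,z)\in Q$ at which $b>0$, $K_y^{(2)}\ne0$, and $\gamma_n(y,z,t)\ne0$ for all $n\geq1$ and all real $t$ with $t^2=\tau_n(z)$. A \emph{characteristic} is a solution curve of $dy/dz=\pm\sqrt{\tau_n(z)}$ over a whole component of $\{z\in(0,d):\tau_n(z)>0\}$, for some $n\geq 1$ and a fixed sign.
\end{definition}

Only indices $n\le n_0$ occur here, so $\cG$ is open. It is invariant under $y\mapsto-y$, because $\gamma_n(-y,z,-t)=\gamma_n(y,z,t)$.

\section{Existence result}\label{sec:exist}

\begin{assumption}\label{ass}
The wave numbers $(k,l)\in\fK$ have the following properties.
\begin{itemize}
\item[(i)] The non-resonance condition \eqref{eq:nonres} holds.
\item[(ii)] All zeros of the functions $\tau_n$ are simple and lie in $(0,d)$.
\item[(iii)] Every characteristic meets $\cG$.
\end{itemize}
\end{assumption}

\begin{remark}
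Part (i) is not a Diophantine condition: no bound on $\cD_{nj}^{-1}$ is required. Part (iii) is the geometric control condition. It involves only the first $n_0$ terms of the Stokes series.
\end{remark}

\begin{theorem}\label{thm:exist}
Suppose that Assumption~\ref{ass} holds, and let $s_*\ge10$ and $N_0\ge1$ be integers. There are $\eps_0>0$ and a continuous curve
\[
[0,\eps_0)\ni\eps\longmapsto(\xi,p,\phi,c)\in H^{s_*}\times\R
\]
of real symmetric solutions of \eqref{eq:F} such that
\[
\Big\|(\xi,p)-\sum_{m=1}^{N_0}\eps^m(\xi^{(m)},p^{(m)})\Big\|_{s_*}+\Big|c-c_*-\sum_{m=2}^{N_0}\eps^mc_m\Big|\le C\eps^{N_0+1}.
\]
The function $\phi$ is supported in a fixed compact subset of $\cG$, and $\|\phi\|_{s_*}\le C\eps^{N_0+3}$.
\end{theorem}

Assumption~\ref{ass} is in force for the rest of this section. We first solve the linear problem with an artificial damping term supported in $\cG$. We then cancel that term by means of $\psi$.

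\subsection{A damped problem}
By (ii), the characteristics form finitely many families, each parametrised by $\T$. By (iii) and compactness there is a real function $\chi\in C_c^\infty(\cG)$, even in $y$, that does not vanish identically on any characteristic. Let $\Upsilon=(1-\partial_y^2-\partial_z^2)^{-1/2}$, acting on $\T\times\R$, and put
\[
\Gamma=\chi\Upsilon\chi\Pi .
\]
This operator is nonnegative on $L^2$ and bounded from $H^{s}$ to $H^{s+1}$. For a self-adjoint fibre operator $B$ and a number $\delta\ge0$ we set
\[
T=\PP(L_0+B+i\Gamma+i\delta).
\]

\begin{lemma}\label{lem:ell}
Let $s\ge1$. If $|B|_0+\delta$ is small enough, depending on $s$, then every $v\in\fV$ satisfies
\[
\|v\|_s\le C\big(\|\partial_y^sv\|_0+(1+|B|_s)\|v\|_0+\|Tv\|_s\big).
\]
\end{lemma}

\begin{proof}
Let $f=\PP L_0v$. Since $L_0$ is positive on the modes $|n|>n_0$, the horizontal derivatives of $(1-\Pi)v$ of order at most $s$ are bounded in $L^2$ by $C\|f\|_s$. Those of $\Pi v$ are bounded by $C(\|\partial_y^sv\|_0+\|v\|_0)$. As $v$ is divergence free and $L_0v-f$ is a gradient,
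\begin{equation}\label{eq:normal}
\partial_zv_3=-\partial_xv_1-\partial_yv_2,\qquad\partial_z(L_0v-f)_j=\partial_j(L_0v-f)_3\quad(j=1,2).
\end{equation}
The horizontal $2\times2$ block of $L_0$ is invertible. Induction on the number of $z$-derivatives therefore gives $\|v\|_s\le C(\|\partial_y^sv\|_0+\|v\|_0+\|f\|_s)$. Now insert $f=Tv-\PP(B+i\Gamma+i\delta)v$, and use \eqref{eq:tame}, the bound $\|\Gamma v\|_s\le C\|v\|_{s-1}$ and interpolation.
\end{proof}

The next estimate loses one derivative. It is nevertheless stable under perturbations $B$ of the same order as $L_0$, because $B$ is self-adjoint.

\begin{lemma}\label{lem:base}
There are $\delta_0,C>0$ such that $\|v\|_0\le C\|Tv\|_1$ for all $v\in\fV$ whenever $|B|_4+\delta\le\delta_0$.
\end{lemma}

\begin{proof}
Otherwise there are sequences $v\in\fV$, $q$, $f$, $B$, $\delta$, whose index we suppress, with $q$ oscillating and
\begin{equation}\label{eq:seq}
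(L_0+B+i\Gamma+i\delta)v+\nabla q=f,\qquad\|v\|_0=1,\qquad\|f\|_1+|B|_4+\delta\to0 .
\end{equation}
We shall show that a subsequence of $v$ tends to zero in $L^2$, which is a contradiction.

\emph{Step 1: the weak limit is zero.} Suppose that $v\rightharpoonup v_\infty$. Pairing \eqref{eq:seq} with $v$ and taking imaginary parts gives $(\Gamma v,v)\to0$. Hence $\chi\Pi v_\infty=0$ and $\PP L_0v_\infty=0$. By \eqref{eq:nonres}, the third component of $v_\infty$ is $W(z)$ times a linear combination of $e^{\pm ix\pm iy}$. It vanishes on an open set, so it is zero, and then $v_\infty=0$. It follows that $q\rightharpoonup0$ in $H^1$, and so $q\to0$ in $L^2$.

\emph{Step 2: removal of $\delta$.} Differentiate \eqref{eq:seq} in $y$, pair with $v_y$ and take imaginary parts. Since $[\partial_y,\Gamma]$ is compact,
\[
\delta\|v_y\|_0\le\|f\|_1+|B|_1+\|[\partial_y,\Gamma]v\|_0\to0 .
\]
Lemma~\ref{lem:ell} then gives $\delta\|v\|_1\to0$. We absorb $i\delta v$ into $f$ and assume from now on that $\delta=0$.

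\emph{Step 3: the defect measures.} Since $\Gamma$ is compact, $L_0v+\nabla q\to0$ in $L^2$. Pairing with $(1-\Pi)v$ shows that $(1-\Pi)v\to0$. The first component of the equation then shows that $v_1\to0$. For $0<|n|\le n_0$, let $V_n$ and $q_n$ be the $n$th Fourier coefficients of $(v_2,v_3)$ and $q$. With $\nabla'=(\partial_y,\partial_z)$ we have
\begin{equation}\label{eq:2d}
\nabla'\cdot V_n\to0,\qquad\mathsf A_nV_n+\nabla'q_n\to0\qquad\text{in }L^2(Q),
\end{equation}
where $\mathsf A_n=\mu_*k^2l^{-2}\diag(1,-\tau_n)$. Let $\kappa=(\kappa_2,\kappa_3)$ be dual to $(y,z)$, and let $\kappa^\perp=(-\kappa_3,\kappa_2)$. By the first relation, the defect measure of $V_n$ has the form $\kappa^\perp(\kappa^\perp)^T\nu_n$ with a scalar measure $\nu_n\ge0$. Taking the curl of the second shows that $\nu_n$ is supported on the zero set of
\[
\ell_n=\kappa^\perp\cdot\mathsf A_n\kappa^\perp=\mu_*k^2l^{-2}(\kappa_3^2-\tau_n\kappa_2^2).
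\]
On this set $\kappa_2\ne0$ and $b>0$. In particular, the zero sets are disjoint for different values of $|n|$.

\emph{Step 4: the measures vanish where $\chi\neq0$.} Pair \eqref{eq:seq} with $|\partial_y|v\in\fV$ and take imaginary parts. By \eqref{eq:comm}, $\re(\Gamma v,|\partial_y|v)\to0$. Now $[\chi,|\partial_y|]$ is bounded and $\Upsilon\chi\Pi v\to0$ in $L^2$. Hence $(|\partial_y|\Upsilon\chi\Pi v,\chi\Pi v)\to0$. Since $|\partial_y|\Upsilon\ge-\partial_y^2\Upsilon^2\geq0$, we get $\int\chi^2\kappa_2^2\,d\nu_n=0$. Thus $\chi\nu_n=0$, which means that $\chi\Pi v\to0$ in $L^2$. Therefore $\Gamma v\to0$ in $H^1$, and we absorb this term into $f$ as well.

\emph{Step 5: propagation.} Let $A$ be a skew-adjoint scalar pseudodifferential operator of order one, with principal symbol $ia$. Pair \eqref{eq:seq} with $Av$ and take real parts. We have $(f,Av)=-(Af,v)\to0$, and $2\re(Bv,Av)=([B,A]v,v)\to0$ by \eqref{eq:comm}. Since $(\nabla Aq,v)=0$, what remains is
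\begin{equation}\label{eq:virial}
([L_0,A]v,v)+2\re([\nabla,A]q,v)\to0 .
\end{equation}
On $\{\ell_n=0\}$ we have $\mathsf A_n\kappa^\perp=\varsigma\kappa$ for a scalar $\varsigma$, and $\nabla_\kappa\ell_n=-2\varsigma\kappa^\perp$. The principal symbol of $[\mathsf A_n,A]$ is $-\mathsf A_n'\partial_{\kappa_3}a$. Up to an operator of order zero, $[\nabla',A]$ is the composition of $\nabla'$ with an operator whose symbol is $(\nabla'a)\kappa^T/|\kappa|^2$. By \eqref{eq:2d}, the limit of \eqref{eq:virial} is therefore
\[
0=\sum_n\int\big(-\partial_z\ell_n\,\partial_{\kappa_3}a-2\varsigma\kappa^\perp\cdot\nabla'a\big)\,d\nu_n=\sum_n\int\{\ell_n,a\}\,d\nu_n .
\]
As the zero sets are disjoint, this identity holds for each measure $\nu_n+\nu_{-n}$ separately. The Hamiltonian flow of $\ell_n$ conserves $\kappa_2$, and $\{\ell_n,a\}$ is homogeneous of degree two. Hence $\kappa_2^2(\nu_n+\nu_{-n})$, transported radially to $\{|\kappa_2|=1\}$, is invariant under this flow over $Q$.

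After a change of time, the flow on $\{\ell_n=0,\ |\kappa_2|=1\}$ is
\[
\dot z=\kappa_3,\qquad\dot\kappa_3=\tfrac12\tau_n',\qquad\dot y=-\tau_n\kappa_2,\qquad\kappa_3^2=\tau_n .
\]
By (ii), an orbit turns around at each zero of $\tau_n$, and it can only end at a wall. So every maximal orbit sweeps out a whole characteristic, and thus meets $\{\chi\ne0\}$. By Step 4 all the $\nu_n$ vanish. That is, $v\to0$ in $L^2_{\rm loc}(\Omega)$.

\emph{Step 6: the walls.} Along a subsequence, the squared moduli of the two components of $V_n$, integrated in $y$, converge to measures on $[0,d]$. These are supported at the endpoints. Let $m_{n,2}$ and $m_{n,3}$ be their masses at $z=0$. Pair the second relation in \eqref{eq:2d} with $V_n$ times a cutoff in $z$. The term with $q_n$ tends to zero after an integration by parts, and we obtain
\[
m_{n,2}=\tau_n(0)m_{n,3}.
\]
The derivation of \eqref{eq:virial} also applies to $A=\beta\partial_z+\frac12\beta'$, where $\beta(z)=z$ near $0$ and $\beta=0$ near $d$. For this operator $[B,A]=-\beta B_z$, $[L_0,A]=-\beta\partial_zL_0$ and $[\nabla,A]q=(\beta'q_z+\frac12\beta''q)e_3$. Using \eqref{eq:2d}, we find $\sum_n\tau_n(0)m_{n,3}=0$. Hence all $m_{n,2}$ vanish. Since $\tau_n(0)\ne0$, so do all $m_{n,3}$. The same argument applies at $z=d$, and so $v\to0$ in $L^2$.
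\end{proof}

\begin{proposition}\label{prop:damped}
Let $S\ge1$. If $|B|_4$ is small enough, depending on $S$, there is a linear operator $\cT_B$ on oscillating fields such that $v=\cT_Bf$ satisfies $\PP v=v$, $\PP(L_0+B+i\Gamma)v=\PP f$ and
\begin{equation}\label{eq:damped}
\|v\|_s\le C(\|f\|_{s+1}+|B|_{s+1}\|f\|_1),\qquad0\le s\le S .
\end{equation}
It commutes with every horizontal reflection or translation in $x$ that commutes with $B$ and $\Gamma$. For $B=0$ the estimate holds for all $s$.
\end{proposition}

\begin{proof}
First let $\delta>0$ be small. The imaginary part of $T$ is at least $\delta$, so $T$ is invertible on the $L^2$ closure of $\fV$. Let $f$ be smooth and put $v=T^{-1}\PP f$. Conjugating $T$ by horizontal translations gives a smooth family of invertible operators. Hence all horizontal derivatives of $v$ lie in $L^2$. Identities \eqref{eq:normal} hold with $L_0+B+i\delta$ in place of $L_0$ and $f-i\Gamma v$ in place of $f$. They show that if $v$ and all its horizontal derivatives lie in $H^s$, then they lie in $H^{s+1}$. Thus $v\in\fV$.

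Apply Lemma~\ref{lem:base} to $v$ and to $\partial_y^sv$. Using \eqref{eq:tame} and $\|[\partial_y^s,\Gamma]v\|_1\le C\|v\|_{s-1}$, we get $\|v\|_0\le C\|f\|_1$ and
\[
\|\partial_y^sv\|_0\le C(\|f\|_{s+1}+|B|_1\|v\|_s+|B|_{s+1}\|v\|_0+\|v\|_{s-1}).
\]
Lemma~\ref{lem:ell} and interpolation now give \eqref{eq:damped}, uniformly in $\delta$. By the resolvent identity, $v$ converges in $L^2$ as $\delta\to0$. We define $\cT_Bf$ to be the limit, which does not depend on $S$, and extend $\cT_B$ by density.
\end{proof}

\subsection{Removing the damping}
In this subsection all fields are symmetric and oscillating. In a triple $(v,q,\psi)$ we always require that $\PP v=v$, that $q$ is symmetric and oscillating, and that $\psi(y,z)$ is even in $y$ and compactly supported in $\cG$. We write
\[
\|(v,q,\psi)\|_{[s]}=\|v\|_s+\|q\|_{s+1}+\|\psi\|_{s+1}.
\]

The control $\psi$ reaches the $n$th harmonic only at order $\eps^n$. We therefore let $\Sigma_\eps$ multiply the mode $e^{inx}$ by $\eps^{\omega(n)}$, where $\omega(n)=\min(|n|,n_0)$. It leaves $\psi$ unchanged. A term of order $\eps^j$ in $\cA_\eps$ that maps frequency $m$ to frequency $n$ satisfies $j\ge|n-m|\ge\omega(n)-\omega(m)$. Hence
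\[
\Sigma_\eps^{-1}\cA_\eps\Sigma_\eps=\sum_{j\ge0}\eps^j\cA_j^\sharp
\]
contains no negative powers of $\eps$. Each $\cA_j^\sharp$ preserves finiteness of the degree. It is a differential operator in $(y,z)$, of order zero in $v$ and of order at most one in $(q,\psi)$. By symmetry it suffices to record the Fourier coefficients with $n\ge1$. For these, the cases of equality above give
\begin{equation}\label{eq:sharp}
\big(\cA_0^\sharp(v,q,\psi)\big)_n=L_{nn}v_n+(in,\nabla')q_n+
\begin{cases}\displaystyle\sum_{0<m<n}L_{nm}v_m+\frac{\psi_y}{K^{(2)}_y}M_n,&n\le n_0,\\[3mm]0,&n>n_0.\end{cases}
\end{equation}

\begin{lemma}\label{lem:sharp}
Fix $n_1\ge n_0$, and consider fields of degree at most $n_1$.
\begin{itemize}
\item[(i)] Let $\cC\subset\cG$ be compact. There are pseudodifferential operators $E\colon f\mapsto(v,q,\psi)$, of orders $(0,-1,-1)$, and $\mathcal R$, of order $-\infty$, such that $\cA_0^\sharp Ef=f+\mathcal Rf$ for all $f$ supported in $\T\times\cC$. Their kernels are compactly supported in $\cG\times\cG$.
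\item[(ii)] The operator $\cA_0^\sharp$ has a continuous linear right inverse $E_\infty\colon C^\infty\to C^\infty$. Its $\psi$-component is supported in a fixed compact subset of $\cG$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Write $v_n=(in,\nabla')\times a_n$. Then \eqref{eq:sharp} is a first-order system $\mathcal P$ for finitely many functions $a_n,q_n,\psi$ on $\cG$. We claim that its principal symbol is surjective.

Identify $\kappa$ and $\kappa^\perp$ with vectors in $\{0\}\times\R^2$. At the level of symbols, $v_n$ ranges over the span of $e_1$ and $\kappa^\perp$, and $q_n$ contributes an arbitrary multiple of $\kappa$. It is thus enough to match the components along $e_1$ and $\kappa^\perp$. In this basis the bilinear form of $L_{nn}$ is $\diag(\mu_*,\ell_n)$. If no $\ell_n$ vanishes, the triangular system can be solved with $\psi=0$.

Otherwise exactly one $\ell_n$ vanishes. In that case $n\le n_0$, $\kappa_2\ne0$, and $\kappa^\perp$ is parallel to $e=(0,t,1)$ with $t^2=\tau_n$. For $m\ne n$ we have $e\cdot L_{mm}e=b(n^{-2}-m^{-2})\ne0$. Solve the equations with $m<n$ for $v_m$ in terms of $\psi$. The $e$-component of the $n$th equation does not contain $v_n$. By \eqref{eq:rec}, the coefficient of $\psi$ in it is $i\kappa_2\gamma_n/K_y^{(2)}$, which is nonzero on $\cG$. This determines $\psi$. The remaining equations can then be solved in turn, which proves the claim.

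Hence $\mathcal P\mathcal P^*$ is elliptic on $\cG$. Compose $\mathcal P^*$ with a parametrix of $\mathcal P\mathcal P^*$, and cut off on both sides with a function in $C_c^\infty(\cG)$ that equals one near $\cC$. Passing from $a_n$ to $v_n$ and averaging over the reflection in $y$ gives $E$.

(ii) Let $\mathcal H$ be the space of fields under consideration with the norm of $H^{n_0}$. We first show that $\cA_0^\sharp$ maps the smooth triples onto a dense subspace of $\mathcal H$. By \eqref{eq:nonres}, the diagonal part of \eqref{eq:sharp} at a frequency $n\ge2$ attains every smooth trigonometric polynomial in $y$. At $n=1$ it attains those that are orthogonal to $\xi^{(1)}$. By descending induction on $n$, the closure of the range contains every element of $\mathcal H$ that is $L^2$-orthogonal to $\xi^{(1)}$. Moreover,
\[
\big(\cA_0^\sharp(0,0,\psi),\xi^{(1)}\big)=4\pi\int_Q\psi_y\,\frac{K^{(2)}}{K_y^{(2)}}\,dy\,dz .
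\]
By \eqref{eq:K2}, the quotient is odd in $y$ and is not constant on any $y$-interval in $\cG$. So the integral is nonzero for some even $\psi\in C_c^\infty(\cG)$, and the range is dense.

Let $\mathcal N$ be the operator formed by the matrices $L_{nm}$, $0<m<n\le n_0$. Since $\cT_0$ preserves frequencies, $(\cT_0\mathcal N)^{n_0}=0$. Hence $v=\sum_{j<n_0}(-\cT_0\mathcal N)^j\cT_0f$ solves
\[
(L_0+\mathcal N+i\Gamma)v+\nabla q=f
\]
for some $q$, with a loss of $n_0$ derivatives. Take $E$ from (i) with $\cC=\supp\chi$, and put $E'f=(v,q,0)+E(i\Gamma v)$. Then $\cA_0^\sharp E'=I+Z'$, where $Z'f=\mathcal R(i\Gamma v)$ is continuous from $\mathcal H$ to $C^\infty$. In particular, $Z'$ is compact on $\mathcal H$. By density there is a finite-rank operator $E''$, with values in the smooth triples, such that $Z=Z'+\cA_0^\sharp E''$ has norm less than one on $\mathcal H$. The operator $(I+Z)^{-1}=I-Z(I+Z)^{-1}$ is continuous on $C^\infty$, and we take $E_\infty=(E'+E'')(I+Z)^{-1}$.
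\end{proof}

\begin{proposition}\label{prop:control}
There are linear operators $E_\eps\colon f\mapsto(v,q,\psi)$, defined on the fields of degree at most $n_0$ that are supported in $\T\times\supp\chi$, such that
\[
\|E_\eps f\|_{[s]}\le C\eps^{-n_0}\|f\|_s,\qquad\|\cA_\eps E_\eps f-f\|_s\le C\eps\|f\|_s
\]
for every $s\geq0$ and all small $\eps>0$. They depend continuously on $\eps$, and $\psi$ is supported in a compact set $\cC\subset\cG$ that does not depend on $\eps$ or $f$.
\end{proposition}

\begin{proof}
Call an operator on these fields \emph{admissible} if its values have bounded degree and it is a sum $F'+F''$ of the following kind. The operator $F'$ is pseudodifferential of order zero, with kernel compactly supported in $\cG\times\cG$, and $F''$ is continuous from $L^2$ to $C^\infty$. The identity is admissible, since it agrees with a cutoff on these fields. Given an admissible operator, use Lemma~\ref{lem:sharp} to form
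\[
\widehat E=EF'+E_\infty(F''-\mathcal RF').
\]
Then $\cA_0^\sharp\widehat E=F'+F''$ and $\|\widehat Ef\|_{[s]}\le C\|f\|_s$, and every $\cA_j^\sharp\widehat E$ is again admissible. We can therefore solve, one after another,
\[
\cA_0^\sharp\widehat E_0=I,\qquad\cA_0^\sharp\widehat E_j=-\sum_{m<j}\cA^\sharp_{j-m}\widehat E_m\quad(1\le j\le n_0).
\]
The operator $\cA_\eps\Sigma_\eps\sum_j\eps^j\widehat E_j-\Sigma_\eps$ is analytic in $\eps$ as a bounded operator in the norm of $H^s$. By construction, its Taylor coefficients vanish up to order $n_0$. Since $\Sigma_\eps^{-1}=O(\eps^{-n_0})$, we may take $E_\eps=\Sigma_\eps\big(\sum_j\eps^j\widehat E_j\big)\Sigma_\eps^{-1}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:exist}}
We apply Theorem~\ref{thm:NM} with
\[
\alpha=N_0+21,\qquad S=2(\alpha+51)(s_*+10),\qquad\Theta=\eps^{-2n_0-3},
\]
and truncate the Stokes series at order $N=(2n_0+3)\alpha$. Let $\cC$ be the set in Proposition~\ref{prop:control}, which we may take to be invariant under $y\mapsto-y$. Choose $r_0>0$ so that the closed $r_0$-neighbourhood of $\cC$ lies in $\cG$. We fix $c=c_\eps$, write
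\[
(\xi,p,\phi)=(\xi_\eps,p_\eps,0)+\eps^2w,
\]
and regard $\cF$ as a function of $w$. For $0\le r\le r_0$, let $\fX_r$ consist of the real symmetric $w\in H^{10}$ for which $\xi$ and $p$ are oscillating, $\xi_3=0$ on $\partial\Omega$, and $\phi$ is independent of $x$ and supported within distance $r$ of $\cC$. By Lemma~\ref{lem:stokes}, $\|\cF(0)\|_0\le C\eps^{N+1}\le\Theta^{-\alpha}$ for small $\eps$.

\emph{Smoothing operators.} Extend $\xi$ and $p$ across the walls by reflections of high order, and extend $\phi$ by zero. Convolve at scale $1/\vartheta$ with a smooth kernel that is supported in the unit ball, is even in each variable, has integral one, and has vanishing moments of orders $1,\dots,S$. Finally, subtract from $\xi_3$ the function that is affine in $z$ and has the same traces. The last step costs at most one derivative, so \eqref{eq:smooth} holds.

\emph{Uniform bounds.} On the $r_0$-neighbourhood of $\cC$, the function $K_y/\eps^2$ is bounded away from zero. Hence $\mu$, $R$, $Y/\eps$, $\eps^2H$ and the coefficients of $\eps^2M$ are built from $\eps$ and the derivatives of $w$ of order at most three by means of smooth functions and averaging in $x$. No negative powers of $\eps$ occur. The standard product and composition estimates give hypothesis (i) of Theorem~\ref{thm:NM}. For smooth $w$ with $\|w\|_{10}$ small they also give
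\begin{equation}\label{eq:pert}
|L_\eps-L_0|_s\le C\eps,\qquad|L-L_\eps|_s\le C\|w\|_{s+5}.
\end{equation}
The $C^s$ norms of the coefficients of $\eps^2M-M_\eps$ satisfy the second bound too.

\emph{A right inverse.} Let $w\in\fX_r$ be smooth, with $\|w\|_{10}<1/\Theta\le\eps^{n_0+1}$. Put
\[
\cA(v,q,\psi)=Lv+\nabla q+\eps^2M\psi .
\]
By \eqref{eq:pert}, Proposition~\ref{prop:damped} applies to $B=L-L_0$. For a symmetric oscillating $f$, let $v=\cT_Bf$, and define $q$ by $(L+i\Gamma)v+\nabla q=f$. Set $\mathcal Bf=(v,q,0)+E_\eps(i\Gamma v)$. Then
\[
\cA\mathcal B=I+Z,\qquad Zf=(\cA E_\eps-I)(i\Gamma v).
\]
For $1\le s\le S+1$ we have $\|\Gamma v\|_s\le C(\|f\|_s+\|w\|_{s+5}\|f\|_1)$, since $\Gamma$ regains the derivative lost in \eqref{eq:damped}. By Proposition~\ref{prop:control}, \eqref{eq:tame} and \eqref{eq:pert},
\[
\|Zf\|_s\le C\eps\|f\|_s+C\eps^{-n_0}\|w\|_{s+5}\|f\|_1 .
\]
In particular, $\|Zf\|_1\le C\eps\|f\|_1$. For small $\eps$ the Neumann series of $I+Z$ therefore converges in each of these norms, and
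\[
\|(I+Z)^{-1}f\|_s\le C(\|f\|_s+\eps^{-n_0}\|w\|_{s+5}\|f\|_1).
\]
Thus $(v,q,\psi)=\mathcal B(I+Z)^{-1}f$ solves $\cA(v,q,\psi)=f$, and
\begin{equation}\label{eq:inverse}
\|(v,q,\psi)\|_{[s]}\le C\eps^{-2n_0}(\|f\|_{s+1}+\|w\|_{s+6}\|f\|_1),\qquad0\le s\le S .
\end{equation}
Since $\cA$ is real, we may take the real part of this solution when $f$ is real.

\emph{The Newton step.} By solving a Neumann problem we find a symmetric oscillating field $v^0$, tangent to the walls, with $\nabla\cdot v^0=-|\partial_x|J^\circ$ and $\|v^0\|_s\le C\|J^\circ\|_s$. Solve $\cA(v,q,\psi)=|\partial_x|^{-1}\cE-Lv^0$ as above. Let $\eps^2h$ be the variation \eqref{eq:good} associated with $(v+v^0,q,\eps^2\psi)$. Its $\phi$-component is supported in $\supp\phi\cup\cC$, so $h\in\fX_r$. By Lemma~\ref{lem:der}, $\cF(w)+\cF'(w)h$ consists only of the terms that are bilinear in $\cF(w)$ and $\eta$. Hence \eqref{eq:inverse} gives
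\begin{align*}
\|h\|_s&\le C\eps^{-2n_0-2}\big(\|\cF(w)\|_{s+10}+\|w\|_{s+10}\|\cF(w)\|_{10}\big),\qquad s\le S,\\
\|\cF(w)+\cF'(w)h\|_0&\le C\eps^{-2n_0-2}\|\cF(w)\|_{10}^2 .
\end{align*}
For small $\eps$ this is hypothesis (ii) of Theorem~\ref{thm:NM}.

We obtain a zero of $\cF$ with $\|w\|_{s_*}\le2\Theta^{5-\alpha}\le\eps^{N_0+1}$, and the stated estimates follow. By the resolvent identity, $\cT_Bf$ depends continuously on $B$. So each iterate in Appendix~\ref{sec:NM} is a continuous function of $\eps>0$. The iterates converge uniformly in $\eps$, and hence the limit is continuous too. Continuity at $\eps=0$ follows from the estimates. \qed

\section{On Assumption~\ref{ass}}\label{sec:ass}

We repeatedly use the fact that an analytic function on the connected set $\fK$ either vanishes identically or is nonzero almost everywhere.

\subsection{Resonances and turning points}

\begin{proposition}\label{prop:i-ii}
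Parts (i) and (ii) of Assumption~\ref{ass} hold for almost every $(k,l)\in\fK$.
\end{proposition}

\begin{proof}
The operator $\cD_{nj}$ fails to be injective exactly when one of the analytic functions
\[
\Lambda_i(c_*,n^2\sigma\lambda_{nj}/\lambda)-\lambda_{nj},\qquad i\ge1,
\]
vanishes. Note that $\lambda_{nj}=1+(j/n)^2(\lambda-1)$. If $i\ne\iota$, the function is nonzero near $(\sigma,\lambda)=(0,1)$. If $i=\iota$ and $j\ne n$, it tends to $\lambda-\lambda_{nj}\ne0$ as $\sigma\to0$. If $i=\iota$ and $j=n\ge2$, it is positive by \eqref{eq:mono}. This proves (i).

The zeros of $\tau_n$ are the points of $\{b>0\}$ at which $U+\sqrt{b/\rho_0}/(nk)$ takes the value $c_*$. So (ii) holds unless, for some $n$, the speed $c_*$ is a critical value of this function or its value at a wall. For fixed $k$ these values form a null set, by Sard's theorem. Differentiating $\Lambda_\iota(c_*,\sigma)=\sigma/k^2$ and using \eqref{eq:mono}, we find $\partial_lc_*>0$. The exceptional values of $l$ therefore form a null set. The exceptional set is closed in $\fK$ for each $n$, so Fubini's theorem completes the proof.
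\end{proof}

\subsection{The control condition}
The coupling coefficients are complicated, but they can be computed for long waves. We fix $\lambda\in(1,2)$ close to $1$, put $l=k\sqrt{\lambda-1}$, and let $k\to0$. Then $c_*$ and $W$ have limits, which are close to $c_0$ and $W_0$. Define $a_1=\frac14$ and
\begin{equation}\label{eq:an}
\lambda(n^2-1)a_n\int_0^d\mu_*W^2\,dz=\frac32\Big(\int_0^d\mu_*W'^3\,dz\Big)\sum_{0<m<n}a_ma_{n-m},\qquad n\ge2 .
\end{equation}
By induction, all terms in the sum have the same sign. Under \eqref{eq:kdv}, every $a_n$ therefore has a nonzero limit as $k\to0$.

\begin{lemma}\label{lem:long}
Write $\xi_n=\sum_{|j|\le n}\xi_{nj}(z)e^{ijy}$. For each $n$, these coefficients are well defined for small $k$. In every $C^r[0,d]$ they satisfy $\xi_{nj}=O(k^{4-2n})$ for $|j|<n$, and
\[
\xi_{n,\pm n}=a_nk^{2-2n}\Big(\frac{iW'}{n\lambda},\ \pm\frac{i(\lambda-1)W'}{n\lambda},\ W\Big)+O(k^{4-2n}).
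\]
\end{lemma}

\begin{proof}
The terms $\eps^ne^{inx}$ of the Stokes series satisfy a closed system. Namely, the formal displacement $\sum_n\eps^n\xi_ne^{inx}$, with vertical component $\mathsf w$, solves
\begin{equation}\label{eq:top}
\mu_*\theta+b\,\mathsf w\,e_3+\nabla\varpi=0,\qquad J=1 .
\end{equation}
We argue by induction on $n$, the case $n=1$ being explicit. For $n\ge2$, the source terms in the equations for $\xi_n$ are products of at least two earlier coefficients whose indices add up to $n$. They are therefore $O(k^{4-2n})$.

Suppose that $|j|<n$. Then $1\le\lambda_{nj}<\lambda$. In the limit $k\to0$ we have $\Lambda_\iota=\lambda$, and any smaller eigenvalue is less than $1$, because $\lambda$ is close to $1$. Thus $\cD_{nj}^{-1}$ stays bounded, which proves the first claim.

By symmetry it remains to treat $j=n$. These terms form a solution of \eqref{eq:top} that depends only on $x+y$ and $z$. Let $\mathsf w$ now be its vertical component, and let $\mathsf h$ be the sum of its horizontal components. Comparing the two horizontal equations shows that those components are $\mathsf h/\lambda$ and $(\lambda-1)\mathsf h/\lambda$. The system becomes
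\begin{align*}
\mu_*(\mathsf h_x+\tfrac12\mathsf h_x^2)+\lambda\varpi&=-\tfrac12\lambda k^2\mu_*\mathsf w_x^2,\\
\mu_*\mathsf h_{xx}\mathsf h_z+\lambda(k^2\mu_*\mathsf w_{xx}+b\mathsf w+\varpi_z)&=-\lambda k^2\mu_*\mathsf w_{xx}\mathsf w_z,\\
\mathsf h_x+\mathsf w_z+\mathsf h_x\mathsf w_z-\mathsf h_z\mathsf w_x&=0 .
\end{align*}
Up to quadratic terms that carry a factor $k^2$, elimination of $\varpi$ gives
\begin{equation}\label{eq:plane}
(\mu_*\mathsf w_z)_z+\lambda(b\mathsf w+k^2\mu_*\mathsf w_{xx})=-\mu_*\mathsf h_{xx}\mathsf h_z-\big(\mu_*(\mathsf h_x\mathsf w_z-\mathsf h_z\mathsf w_x-\tfrac12\mathsf h_x^2)\big)_z .
\end{equation}
At order $n$ the left side is $(\cD_{11}-\lambda(n^2-1)k^2\mu_*)\mathsf w_n$. This operator is invertible for small $k>0$, and uniformly so on the functions orthogonal to $\mu_*W$. Hence $\mathsf w_n=\hat a_nW+O(k^{4-2n})$ for some number $\hat a_n$.

By the induction hypothesis, we make an error $O(k^{6-2n})$ at order $n$ if we evaluate the right side of \eqref{eq:plane} on
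\[
\mathsf w=AW,\qquad\mathsf h=-(\partial_x^{-1}A)W',\qquad A=\sum_m\eps^ma_mk^{2-2m}e^{im(x+y)} .
\]
The terms omitted from \eqref{eq:plane} are of the same size as this error. Multiply by $W$ and integrate in $z$. The two terms containing $A_x\partial_x^{-1}A$ cancel, and the right side becomes $-\frac32A^2\int\mu_*W'^3\,dz$. At order $n$ the left side becomes $-\lambda(n^2-1)k^2\hat a_n\int\mu_*W^2\,dz$. By \eqref{eq:an}, $\hat a_n=a_nk^{2-2n}+O(k^{4-2n})$. Finally, $\mathsf h_n=i\mathsf w_n'/n+O(k^{4-2n})$.
\end{proof}

\begin{proposition}\label{prop:iii}
If \eqref{eq:kdv} holds, then part (iii) of Assumption~\ref{ass} holds for almost every $(k,l)\in\fK$. Without \eqref{eq:kdv}, it holds for almost every $(k,l)\in\fK$ with $n_0=1$.
\end{proposition}

\begin{proof}
Let $\mathcal Z$ be the set of rational $z_0\in(0,d)$ with $b(z_0)>0$ and $W_0'(z_0)\ne0$. By \eqref{eq:long}, the zeros of $W_0'$ in $\{b>0\}$ are simple. So $\mathcal Z$ is dense in $\{b>0\}$.

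Fix $z_0\in\mathcal Z$ and $n,m\ge1$, and let $t^2=\tau_n(z_0)$ and $\hat t^{\,2}=\tau_m(z_0)$. Put
\[
\gamma_{nm}=t(\partial_z+\hat t\,\partial_y)\gamma_n+\tfrac12\tau_n'\,\partial_t\gamma_n .
\]
When $t$ and $\hat t$ are real and nonzero, $\gamma_{nm}/t$ is the derivative of $\gamma_n(y,z,\pm\sqrt{\tau_n(z)})$ along a characteristic of slope $\hat t$. At $z=z_0$, regard $e^{iny}\gamma_n$ and $e^{iny}\gamma_{nm}$ as polynomials of formal degree $2n$ in $e^{iy}$. Let $\mathsf R$ be the product of their resultants over the four choices of sign of $t$ and $\hat t$. It is a polynomial in $t^2$ and $\hat t^{\,2}$, so it is defined whatever the signs of $\tau_n(z_0)$ and $\tau_m(z_0)$.

The inverse of each Dirichlet problem $\cD_{ij}$ is an analytic family of operators divided by an analytic Wronskian. By Proposition~\ref{prop:i-ii}, the Wronskians that occur in $\xi_2,\dots,\xi_n$ do not vanish identically. Hence $\mathsf R$ is a quotient of analytic functions on $\fK$.

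We claim that $\mathsf R\not\equiv0$. Choose $\lambda$ so close to $1$ that $W'(z_0)$ has a nonzero limit as $k\to0$. The numbers $\tau_n(z_0)$ and $\tau_m(z_0)$ have positive limits. By \eqref{eq:Mn} and \eqref{eq:rec}, $\gamma_n-ne\cdot G\xi_n$ is a sum of products of at least two of the $\xi_j$, with indices adding up to $n$ and with bounded coefficients. Lemma~\ref{lem:long} therefore gives
\begin{align*}
k^{2n-2}\gamma_n&=-2a_n\lambda^{-1}tW'\sin ny+O(k^2),\\
k^{2n-2}\gamma_{nm}&=-2a_n\lambda^{-1}\big(nt^2\hat t\,W'\cos ny+(t^2W''+\tfrac12\tau_n'W')\sin ny\big)+O(k^2).
\end{align*}
In the limit, the first polynomial has full degree and has no root in common with the second. All four resultants are thus nonzero for small $k$, as claimed. Condition \eqref{eq:kdv} was used only to ensure that $a_n\not\to0$ for $n\ge2$. In the same limit, \eqref{eq:K2} shows that $\varkappa(z_0)>0$.

It follows that for almost every $(k,l)$, parts (i) and (ii) hold, and $\mathsf R\ne0$ and $\varkappa(z_0)\ne0$ for all $z_0\in\mathcal Z$ and all $n,m\le n_0$. Fix such a pair and a characteristic. The characteristic crosses a level $z_0\in\mathcal Z$ at which no $\tau_n$ vanishes. Consider along it the function $K_y^{(2)}=-\frac14\varkappa\sin2y$ and the finitely many functions $\gamma_n(y,z,\pm\sqrt{\tau_n})$ with $\tau_n(z_0)>0$. Each of them is either nonzero at $z_0$ or has a simple zero there. All nearby points of the characteristic with $z\ne z_0$ therefore belong to $\cG$.
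\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The inequality $b<4k^2\mu_*$ means that $n_0=1$. By Propositions~\ref{prop:i-ii} and~\ref{prop:iii}, Assumption~\ref{ass} thus holds almost everywhere in both cases. Apply Theorem~\ref{thm:exist} with $s_*=s+10$ and $N_0=1$, and then Proposition~\ref{prop:flat}. We have $\xi=\eps\xi^{(1)}+O(\eps^2)$, $\mu=\mu_*+O(\eps^2)$ and $R=g\rho_0+O(\eps^2)$. Composing with $\Phi^{-1}$ gives the expansions. For small $\eps>0$ the density has nonzero Fourier coefficients at both $(k,l)$ and $(k,-l)$, so it is not constant in any horizontal direction.
\end{proof}

\subsection{Examples}\label{sec:examples}
In the following examples $U=0$, so $\fK=(0,\infty)^2$ for every mode.

\emph{Uniform stratification.} Let $\rho_0=e^{-2az}$ with $a>0$. Up to normalisation, the long-wave modes are $W_0=e^{az}\sin\beta z$, where $\beta=j\pi/d$ and $j\ge1$. A direct computation gives
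\[
\int_0^d\rho_0(W_0')^3\,dz=\frac{2a\beta^3}{a^2+9\beta^2}\big(1-(-1)^je^{ad}\big)\ne0 .
\]
Hence three-dimensional waves of every vertical mode exist for almost all wave numbers.

\emph{Arbitrary stratification.} For any $\rho_0$ and any fixed mode, the min-max principle gives $k^2c_*^2\to\max(b/\rho_0)$ as $k^2+l^2\to\infty$. So $b<4k^2\mu_*$ for all sufficiently short waves, and the second statement of Theorem~\ref{thm:main} applies to them.

\emph{Layered fluids.} The profile $\rho_0$ may be constant on any number of layers, joined by smooth transitions of any positive thickness. In those layers $\mu_c'=0$ and $\phi=0$. By \eqref{eq:ansatz}, the corresponding layers of the wave have exactly the same constant densities. We thus obtain three-dimensional waves in layered fluids like those of \cite{Nilsson,Seth}, with interfaces of finite thickness and no interfacial tension.

\appendix
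\section{A Nash--Moser theorem with a large parameter}\label{sec:NM}

The following is a version of the classical scheme with an approximate right inverse; compare \cite{Zehnder}. We include the proof because we need the dependence on the size of the inverse.

Fix integers $s_*\ge10$ and $\alpha\ge21$, and put $S=2(\alpha+51)(s_*+10)$. Let $\fX_r$, $0\le r\le r_0$, be an increasing family of closed subspaces of $H^{10}$. Assume that there are linear operators $\cS_\vartheta$ that map $\fX_r$ into $\fX_{r+1/\vartheta}\cap C^\infty$ whenever $r+1/\vartheta\le r_0$, and that satisfy
\begin{equation}\label{eq:smooth}
\begin{gathered}
\|\cS_\vartheta h\|_{s_*}\le C_0\vartheta\|h\|_{s_*},\qquad\|\cS_\vartheta h\|_{S+20}\le C_0\vartheta^{21}\|h\|_S,\\
\|h-\cS_\vartheta h\|_{10}\le C_0\vartheta^{11-S}\|h\|_S .
\end{gathered}
\end{equation}

\begin{theorem}\label{thm:NM}
There is $\Theta_*$, depending only on $s_*,\alpha,r_0,C_0$ and $\Omega$, with the following property. Let $\Theta\ge\Theta_*$, and let $\cF$ be a $C^2$ map from the ball $\{w\in\fX_{r_0}:\|w\|_{10}<1/\Theta\}$ to $L^2$ with $\|\cF(0)\|_0\le\Theta^{-\alpha}$. Suppose that:
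\begin{itemize}
\item[(i)] the first and second derivatives of $\cF$ are bounded by $C_0$, and every smooth $w$ in the ball satisfies $\|\cF(w)\|_{S+10}\le C_0(1+\|w\|_{S+20})$;
\item[(ii)] for every smooth $w\in\fX_r$ in the ball there is $h=h(w)\in\fX_r\cap H^S$ such that
\begin{align*}
\|h\|_s&\le\Theta\big(\|\cF(w)\|_{s+10}+\|w\|_{s+10}\|\cF(w)\|_{10}\big),\qquad s\le S,\\
\|\cF(w)+\cF'(w)h\|_0&\le\Theta\|\cF(w)\|_{10}^2 .
\end{align*}
\end{itemize}
Put $\vartheta_j=\Theta^{(3/2)^j}$, $w_0=0$ and $w_{j+1}=w_j+\cS_{\vartheta_j}h(w_j)$. Then $\|w_{j+1}-w_j\|_{s_*}\le\vartheta_j^{5-\alpha}$, and $w_j$ converges in $H^{s_*}$ to a zero $w$ of $\cF$ with $\|w\|_{s_*}\le2\Theta^{5-\alpha}$.
\end{theorem}

\begin{proof}
Together with the bound on the increments, we prove by induction that
\[
\|\cF(w_j)\|_0\le\vartheta_j^{-\alpha},\qquad\|w_j\|_{S+20}\le\vartheta_j^{50}.
\]
This is true for $j=0$. For large $\Theta$ we have $\sum_j1/\vartheta_j\le r_0$ and $\sum_j\vartheta_j^{5-\alpha}\le2\Theta^{5-\alpha}<1/\Theta$, so the iterates stay in the ball.

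Suppose that the claim holds up to $j$, and write $\vartheta=\vartheta_j$ and $h=h(w_j)$. By (i), $\|\cF(w_j)\|_{S+10}\le2C_0\vartheta^{50}$. Interpolation and the choice of $S$ give
\[
\|\cF(w_j)\|_{s_*+10}\le C\vartheta^{1/2-\alpha}\le\vartheta^{1-\alpha},\qquad1+\|w_j\|_{s_*+10}\le C\vartheta^{1/2}\le\vartheta .
\]
By (ii), $\|h\|_{s_*}\le\vartheta^{3-\alpha}$ and $\|h\|_S\le\vartheta^{52}$. From \eqref{eq:smooth} we obtain
\[
\|\cS_\vartheta h\|_{s_*}\le\vartheta^{5-\alpha},\qquad\|w_{j+1}\|_{S+20}\le\vartheta^{50}+C_0\vartheta^{73}\le\vartheta_{j+1}^{50}.
\]
Finally, Taylor's formula gives
\begin{align*}
\|\cF(w_{j+1})\|_0&\le\|\cF(w_j)+\cF'(w_j)h\|_0+C_0\|h-\cS_\vartheta h\|_{10}+C_0\|\cS_\vartheta h\|_{10}^2\\
&\le\vartheta^{3-2\alpha}+C_0^2\vartheta^{63-S}+C_0\vartheta^{10-2\alpha}\le\vartheta^{-3\alpha/2},
\end{align*}
because $\alpha\ge21$. This completes the induction, and the conclusion follows on letting $j\to\infty$.
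\end{proof}

\end{document}
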